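\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{mainThm}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\gx}{(\mathsf{G},\mathsf{X})}
\newcommand{\hy}{(\mathsf{H},\mathsf{Y})}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
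\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\inte}{\mathrm{int}}
\newcommand{\wT}{\widetilde{T}}
\newcommand{\wt}{\tilde{t}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\title[Functoriality of Igusa stacks]{Igusa stacks are functorial for arbitrary homomorphisms of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Igusa stack of a Shimura datum of Hodge type is known to be functorial for morphisms of Shimura data. We prove that it is functorial for all homomorphisms of the $\Q$-groups that uniformize the basic loci. No relation between the Hodge cocharacters is required, the prime $p$ is arbitrary, and the morphism is defined wherever the Newton points allow it. The proof rests on an extension theorem of Hartogs type for morphisms between Igusa stacks. As an application, we construct abelian varieties with real multiplication in characteristic $p$ whose monodromy is any given odd symmetric power of $\mathrm{SL}_2$.
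\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $k$ be an algebraic closure of $\mathbb{F}_p$. For a Shimura datum $\gx$, put $G=\sG_{\Qp}$ and let $\cS_G$ be the Shimura variety at infinite level, viewed as a diamond over $\Cp$. Scholze's fiber product conjecture asks for a v-stack $\Igs_G$, the \emph{Igusa stack}, and a Cartesian diagram
\begin{equation}\label{Eq:Cartesian}
\begin{tikzcd}
\cS_G \arrow{r}{\pi_{\HT}} \arrow{d} & \Fl_G \arrow{d}{\BL}\\
\Igs_G \arrow{r} & \Bun_{G,\mu^{-1}}.
\end{tikzcd}
\end{equation}
Here $\pi_{\HT}$ is the Hodge--Tate period map, and the open substack $\Bun_{G,\mu^{-1}}\subset\Bun_G$ is the image of the Beauville--Laszlo map. Following Zhang's work on the PEL case \cite{Zhang}, Daniels, van Hoften, Kim and Zhang \cite[Theorem I]{DvHKZ} constructed the good reduction part $\Igs_G^\circ$ for all data of Hodge type, and proved that it is functorial for morphisms of Shimura data. Kim \cite{Kim} constructed the whole of $\Igs_G$ and showed that this functoriality holds whenever Igusa stacks exist. Existence is now known for data of abelian type \cite{DvHKZII}.

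A morphism of Shimura data must carry one Hodge cocharacter to the other, and few homomorphisms of groups do so. On the bottom row of \eqref{Eq:Cartesian}, however, $\mu$ appears only as a bound on Newton points, and there are signs that Igusa stacks have more morphisms than Shimura varieties do. Van Hoften and Sempliner \cite{vHS}, building on work of Helm, Tian--Xiao and Xiao--Zhu, conjecture isomorphisms between open parts of the Igusa stacks of pure inner forms, and prove this in many cases. Much earlier, B\"ultel \cite{Bultel} used tensor constructions on unitary Shimura varieties modulo $p$ to obtain monodromy groups that do not occur in characteristic zero.

We show that the condition on Hodge cocharacters can be dropped altogether. Call the group of self-quasi-isogenies of a basic point the \emph{basic group} of the datum. It is a reductive group $I$ over $\Q$, and $\Bun_I\simeq\Bun_G$.

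\begin{MainTheorem}[Theorem \ref{Thm:Functoriality} and Corollary \ref{Cor:Big}]
There is a functor $I\mapsto(\mathbf{Igs}_I\to\Bun_I)$, defined on all connected reductive groups over $\Q$ and all homomorphisms between them, with the following property. For every Shimura datum $\gx$ of Hodge type with basic group $I$, the restriction of the v-stack $\mathbf{Igs}_I$ to $\Bun_{G,\mu^{-1}}$ is $\Igs_G$. In particular $\cS_G\simeq\mathbf{Igs}_I\times_{\Bun_I}\Fl_G$.
\end{MainTheorem}

The substance of this statement is the existence of new morphisms between the known Igusa stacks, which we now describe.

\subsection{Main geometric results}\label{Sub:Results}
Let $\gx$ be of Hodge type. A point $y\colon\Spd k\to\Igs_G^\circ$ determines an abelian variety $A_y$ up to isogeny and a $G$-isocrystal. Let $J_y$ be the automorphism group of this isocrystal and let $\cE_y$ be the associated $G$-bundle. The self-quasi-isogenies of $A_y$ that respect the $\sG$-structure form a $\Q$-group $I_y$. It comes with embeddings
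\begin{equation}\label{Eq:Realizations}
I_{y,\A_f^p}\to\sG_{\A_f^p},\qquad I_{y,\Qp}\to J_y,
\end{equation}
which are isomorphisms when $y$ is basic.

Let $\hy$ be a second datum of Hodge type, let $x$ be a basic point of $\Igs_H^\circ$, and let $f\colon I_x\to I_y$ be any homomorphism of algebraic groups over $\Q$. It induces $f^p\colon\sH_{\A_f^p}\to\sG_{\A_f^p}$ and $f_p\colon J_x\to J_y$. Since $J_x$ is the automorphism group scheme of $\cE_x$ \cite[III.4]{FS}, twisting along $f_p$ gives a morphism
\[
\beta_f\colon\Bun_H\to\Bun_G,\qquad \mathcal{P}\mapsto\underline{\mathrm{Isom}}(\cE_x,\mathcal{P})\times^{J_x}\cE_y .
\]
A morphism of Igusa stacks over $\beta_f$ can only be defined above
\[
U_f=\Bun_{H,\mu^{-1}}\cap\beta_f^{-1}(\Bun_{G,\mu^{-1}}).
\]
This open substack contains the basic point, because $\beta_f(\cE_x)=\cE_y$.

\begin{mainThm}\label{Thm:Functoriality}
Let $\hy$, $\gx$, $x$ and $y$ be as above, with no assumption on $p$.
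\begin{enumerate}[(a)]
\item For every homomorphism $f\colon I_x\to I_y$ there is a unique morphism $\Phi_f$ over $\beta_f$,
\[
\begin{tikzcd}
\Igs_H|_{U_f} \arrow{r}{\Phi_f} \arrow{d} & \Igs_G \arrow{d}\\
U_f \arrow{r}{\beta_f} & \Bun_{G,\mu^{-1}},
\end{tikzcd}
\]
that is $f^p$-equivariant and sends $x$ to $y$. It maps $\Igs_H^\circ|_{U_f}$ into $\Igs_G^\circ$.
\item If $y$ is basic and $g\colon I_y\to I_z$ is another such homomorphism, then $\Phi_g\circ\Phi_f=\Phi_{gf}$ wherever the left side is defined.
\item Conversely, let $f^p\colon\sH_{\A_f^p}\to\sG_{\A_f^p}$ and $f_p\colon J_x\to J_y$ be homomorphisms of group schemes. If a morphism with the properties in \textup{(a)} exists on the basic locus of $\Igs_H$, then $(f^p,f_p)$ comes from a unique $f\colon I_x\to I_y$.
\end{enumerate}
\end{mainThm}

So the domain of $\Phi_f$ cannot be enlarged, and the rationality of $f$ cannot be dropped. By (c), the morphisms constructed in \cite{DvHKZ} and \cite{Kim} between data of Hodge type are among the $\Phi_f$. An invertible $f$ with $y$ basic gives an isomorphism of the kind studied in \cite{vHS}. In general $f$ need not be injective or surjective, and it may send $\mu$ to a cocharacter that is not minuscule.

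We deduce Theorem \ref{Thm:Functoriality} from an extension theorem that involves no Hecke action. For $b\in B(H)$ put $d_b=\langle2\rho,\nu_b\rangle$. Write $\Igs_H^{\bas}$ for the basic locus and $\Hom_\beta$ for the set of morphisms over $\beta$.

\begin{mainThm}\label{Thm:Extension}
Let $\hy$ and $\gx$ be of Hodge type, let $U\subset\Bun_{H,\mu^{-1}}$ be a nonempty open substack, and let $\beta\colon U\to\Bun_{G,\mu^{-1}}$ be any morphism. Then the restriction map
\[
\Hom_\beta(\Igs_H|_U,\Igs_G)\to\Hom_\beta(\Igs_H^{\bas},\Igs_G)
\]
is injective. It is bijective if $d_b\ge2$ for every non-basic $b\in|U|$. Every morphism over $\beta$ maps $\Igs_H^\circ|_U$ into $\Igs_G^\circ$.
\end{mainThm}

\begin{Rem}
We do not treat data of abelian type; our analysis of the boundary uses a Hodge embedding. The Main Theorem is in the spirit of the conjectural ``big'' Igusa stack of \cite[Section 1.1]{Zhang} and \cite[Section 4.2]{DvHKZ}. However, we do not claim that $\mathbf{Igs}_I$ surjects onto $\Bun_I$, and we prove nothing about its geometry away from the open substacks named in the theorem.
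\end{Rem}

\subsection{An application}
The morphisms $\Phi_f$ give correspondences between integral models at parahoric level (Corollary \ref{Cor:Integral}), and hence families of abelian varieties in characteristic $p$. We work out one case.

\begin{mainThm}\label{Thm:Example}
Let $e\ge1$, and let $F$ be a totally real field of degree $d\ge4e-2$ in which $p$ is inert. Over some finitely generated extension of $k$ there is an abelian variety of dimension $de$, with multiplication by $F$, whose $\lambda$-adic algebraic monodromy group is the image of $\Sym^{2e-1}\colon\mathrm{SL}_2\to\mathrm{GL}_{2e}$ for every prime $\lambda\nmid p$ of $F$.
\end{mainThm}

B\"ultel \cite{Bultel} obtains $\Sym^3\oplus\Sym^3$, and notes that his methods do not decide whether $\Sym^3$ itself occurs with real multiplication. The case $e=2$ shows that it does.

\subsection{Outline of the proofs}
Locally on $\Bun_G$, the minimal compactification of the target is affinoid. Extending a morphism therefore amounts to extending functions. The source is locally a limit of finite covers of a polydisc, and the Newton stratum of $b$ specializes to a subset of codimension at least $d_b$ in the reduction of that polydisc. We extend functions across such subsets using Bhatt's theorem on absolute integral closures \cite{Bhatt}. A separate argument, based on the maximum principle, shows that the extension avoids the boundary. The use of affinoid fibers and a Hartogs principle over $\Bun_G$ goes back to Zhang's construction of the compactified Igusa stack \cite[Section 9]{Zhang}, where the idea is credited to Scholze. The approximation of $\pi_{\HT}$ at finite level comes from \cite{ScholzeTorsion}.

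On the basic locus, $\Phi_f$ is the evident map of adelic quotients. The hypothesis $d_b\ge2$ can fail, as it does for the modular curve. It always holds after extending scalars to a suitable totally real field, and $f$ extends along with the groups. This device is due to Piatetski-Shapiro, and is applied to Igusa stacks in \cite{vHS}.

\subsection{Organization of the paper}
Section \ref{Sec:Prelim} collects what we need from the literature. Sections \ref{Sec:Towers} and \ref{Sec:Functions} prove the extension result for functions, first on towers over a polydisc and then on Shimura varieties. Theorems \ref{Thm:Extension}, \ref{Thm:Functoriality} and \ref{Thm:Example} are proved in Sections \ref{Sec:Extension}, \ref{Sec:Functoriality} and \ref{Sec:Example}.

\subsection{Notation and conventions}
We identify $k$ with the residue field of $\Cp$. All v-stacks and morphisms are over $\Spd k$. The letter $C$ denotes a complete algebraically closed extension of $\Cp$. On a diamond over $\Spd\Qp$, the sheaves $\cO$ and $\cO^+$ are the untilted ones.

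Each datum of Hodge type is equipped with an isomorphism $\mathbb{C}\simeq\Cp$ and with a Hodge embedding, given by a symplectic space of dimension at least $4$. This space is $V$ for $\sH$ and $W$ for $\sG$. Objects attached to a Siegel datum are indexed by the symplectic space. The symbol $\mu$ denotes the Hodge cocharacter of the datum in question. All Shimura varieties and Igusa stacks have infinite level away from $p$, and groups act on them from the right. We write $\cS_G^\circ\subset\cS_G\subset\cS_G^*$ for the good reduction locus, the Shimura variety and the limit of the minimal compactifications. Points of $\cS_G^\circ$ or $\Igs_G^\circ$ are called \emph{good}.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Igusa stacks}
A morphism $b\colon\Spd k\to\Bun_G$ is the same as a $G$-isocrystal over $k$ \cite{Anschutz}. We write $\Ig_G^b$ for the fiber of $\Igs_G$ over $b$. If $t\in\Fl_G(C)$ is a point with an isomorphism $\BL(t)\simeq b$, then \eqref{Eq:Cartesian} identifies the fiber of $\cS_G$ over $t$ with $\Ig_G^b\times\Spd C$. We use the following facts about data of Hodge type.

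\begin{enumerate}[(I1)]
\item The map $\BL$ in \eqref{Eq:Cartesian} is a v-cover, and is surjective on $C$-points for every $C$ \cite[Section 6.4]{DvHKZ}. It is universally open, being a profinite torsor followed by a cohomologically smooth map \cite[Section 8.3]{DvHKZ}. By descent, $\Igs_G\to\Bun_G$ is $0$-truncated and separated. The Hecke action on $\cS_G$ comes from an action of $\sG(\A_f^p)$ on $\Igs_G$ over $\Bun_G$ and the action of $G(\Qp)$ on $\Fl_G$ \cite{Kim}.

\item The diagram \eqref{Eq:Cartesian} is functorial for morphisms of Shimura data \cite[Theorem B]{Kim}. For a Hodge embedding, the map
\[
j\colon\Igs_G\to\Igs_W\times_{\Bun_W}\Bun_{G,\mu^{-1}}
\]
is a closed immersion, because $\cS_G\to\cS_W$ is one \cite[Proposition 1.15]{DeligneTravaux}. The good locus and the boundary of $\cS_G^*$ are the preimages of those of $\cS_W^*$, see \cite[Section 5.1]{DvHKZ} for the former.

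\item For $\kappa\supset k$ algebraically closed, $\Igs_G^\circ(\Spd\kappa)$ is the set of $\kappa$-points of a canonical integral model, modulo the quasi-isogenies that respect level structures and $G$-isocrystals \cite[Section 6.5]{DvHKZ}. Every rank one geometric point of $\Igs_G^\circ$ factors through such a point. Indeed, it lifts to a point of the integral model over a valuation ring, and after choosing a section of the residue field this lift is constant modulo a pseudouniformizer, compatibly with the $G$-bundles \cite[Sections 6.2 and 6.4]{DvHKZ}.

\item For $b$ basic, the fiber of $\Igs_G^\circ$ over $b$ is a profinite set, on which any compact open subgroup of $\sG(\A_f^p)\times J_b(\Qp)$ has finitely many orbits. Indeed, the Igusa variety is a torsor under such a subgroup over a central leaf, which has dimension $d_b=0$ \cite[Sections 4.3, 4.4 and 8.7]{DvHKZ}.
\end{enumerate}

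\subsection{Groups of quasi-isogenies}\label{Sub:Iy}
Let $y\in\Igs_G^\circ(\Spd k)$. Its image in $\Igs_W^\circ$ gives a polarized abelian variety $A_y$ up to isogeny, whose prime-to-$p$ Tate module is identified with $W\otimes\A_f^p$. Let $I_y$ be the largest closed subgroup of the unit group of $\End^0(A_y)$ that acts through $\sG$ on the $\ell$-adic Tate modules for $\ell\ne p$, and through $J_y$ on the isocrystal. It contains the scalars and preserves the polarization up to a character $c$. The kernel of $c$ has compact real points, so the identity component of $I_y$ is reductive.

Write $\Ig_y$ for the fiber of $\Igs_G$ over $\cE_y$. It has a base point, again denoted $y$, and an action of $\sG(\A_f^p)\times J_y(\Qp)$. \emph{The stabilizer of the base point is $I_y(\Q)$.} This follows from (I3) in the Siegel case, and then in general because $j$ is injective. In Theorem \ref{Thm:Functoriality}, ``sends $x$ to $y$'' means that the induced map $\Ig_x\to\Ig_y$ preserves base points.

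\subsection{The Siegel case}
\begin{Thm}\label{Thm:Siegel}
Let $V$ be a symplectic space of dimension at least $4$.
\begin{enumerate}[(a)]
\item \textup{(\cite[Theorem 3.3.18]{ScholzeTorsion})} The map $\pi_{\HT}$ extends to $\cS_V^*$. The space $\Fl_V$ is covered by finitely many \emph{standard affinoids} $Q$, the intersection of any two being rational in both, with the following property. The preimage $\cV_Q\subset\cS_V^*$ of $Q$ is affinoid perfectoid, it is the preimage of an affinoid $\cV_{Q,M}$ at every sufficiently small level $M$, and $\varinjlim_M\cO(\cV_{Q,M})$ is dense in $\cO(\cV_Q)$.
\item \textup{(\cite[Theorem 9.40]{Zhang}, \cite[Appendix A]{Kim})} There is an open immersion $\Igs_V\subset\Igs_V^*$ over $\Bun_{V,\mu^{-1}}$ whose pullback to $\Fl_V$ is $\cS_V\subset\cS_V^*$.
\item \textup{(\cite[Section 9]{Zhang}, \cite[Section 4]{CHZ}, following \cite{CSNoncompact,Santos})} At finite level away from $p$, the fiber of $\Igs_V^*$ over $b\colon\Spd k\to\Bun_{V,\mu^{-1}}$ is the canonical compactification of $(\mathfrak{Ig}^{b,*})^\diamond$. Here $\mathfrak{Ig}^{b,*}$ is an affine perfect scheme containing the Igusa variety $\mathfrak{Ig}^b$ as a quasi-compact open. On rank one points, the good locus is $(\mathfrak{Ig}^b)^\diamond$ and the boundary is $(\mathfrak{Ig}^{b,*}\setminus\mathfrak{Ig}^b)^\diamond$.
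\end{enumerate}
\end{Thm}

We use (c) only through a function measuring the distance to the boundary. Let $\Ig_V^{b,*}$ be the fiber of $\Igs_V^*$ over $b$. Choose functions $a_1,\dots,a_r$ on $\mathfrak{Ig}^{b,*}$ that cut out the complement of $\mathfrak{Ig}^b$. On rank one points of $\Ig_V^{b,*}\times\Spd\Cp$ put $\delta=\max_i|a_i|$, with absolute values normalized to extend that of $\Cp^\flat$. Then $\delta$ is a continuous function from the Berkovich space to $[0,1]$, and
\[
\delta=1\text{ exactly at the good points},\qquad\delta=0\text{ exactly on the boundary}.
\]

\begin{Lem}\label{Lem:Delta}
Let $Y$ be a small v-sheaf over $\Spd k$. Given a morphism $Y\to\Ig_V^{b,*}$, pull back $\delta$ to the rank one points of $Y\times\Spd\Cp$.
\begin{enumerate}[(a)]
\item There is a permutation $\sigma$ of these points, independent of $V$, $b$ and the morphism, such that $\delta\circ\sigma=\delta^p$.
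\item If $Y=\Spd\kappa$ for an algebraically closed field $\kappa$, then $\delta$ is identically $0$ or $1$.
\end{enumerate}
\end{Lem}
\begin{proof}
The field $\Cp^\flat$ is a completed algebraic closure of $k(\!(u)\!)$. So $u\mapsto u^{1/p}$ extends to a continuous $k$-automorphism of it. Letting this act on the second factor does not change the $a_i$, and raises the normalized absolute value to the $p$-th power. This proves (a). Part (b) holds because the functions on $\Spd\kappa$ are the elements of $\kappa$.
\end{proof}

\subsection{Newton strata}
Let $n=\dim\Fl_H$. The following estimate is well known, see \cite[Proposition 4.2.23]{CSCompact} and \cite[Section 5]{CFS}.

\begin{Lem}\label{Lem:Dimension}
A chain of specializations in the Newton stratum of $b$ in $\Fl_{H,C}$ has length at most $n-d_b$.
\end{Lem}
\begin{proof}
The local Shimura variety at infinite level is a torsor over this stratum under the automorphism group of the bundle $b$. The identity component of this group is a perfectoid open polydisc of dimension $d_b$ \cite[II.2.5, III.5.1]{FS}. A chain of length $l$ in the stratum therefore gives a chain of length $l+d_b$ in the local Shimura variety. That space is quasi-pro-\'etale over a flag variety of dimension $n$, so $l+d_b\le n$.
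\end{proof}

\begin{Lem}\label{Lem:QuasiSplit}
Let $b_0\in B(H,\mu^{-1})$ be the basic class. If $J=J_{b_0}$ is quasi-split, then $d_b\ge2$ for every non-basic $b\in B(H,\mu^{-1})$.
\end{Lem}
\begin{proof}
We use the classification of \cite{Kottwitz}. Twisting by $b_0$ turns $b$ into a class in $B(J)$ with trivial Kottwitz invariant and dominant Newton point $\nu=\nu_b-\nu_{b_0}$. This class comes from a basic class of the standard Levi subgroup $M\ne J$ that centralizes $\nu$. The Kottwitz invariant of the latter becomes trivial for $J$, so it is represented by an element $\lambda$ of the coroot lattice of $J$.

Choose a Galois orbit of simple roots outside $M$, and let $\omega$ be the sum of the corresponding fundamental weights. This is a Galois invariant rational character of $M$, so $\langle\omega,\nu\rangle=\langle\omega,\lambda\rangle$ is an integer. It is positive, because $\nu$ is dominant and pairs positively with the chosen roots. The other fundamental weights pair nonnegatively with $\nu$. Hence $d_b=2\langle\rho,\nu\rangle\ge2$.
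\end{proof}

\section{Towers over a polydisc}\label{Sec:Towers}

Let $L$ be $\Qp$ or $C$, and let $\B=\B^n_L$ be the closed unit polydisc.

\begin{Def}
A \emph{tower} over $\B$ is a cofiltered limit $X=\varprojlim X_i^\diamondsuit$ with surjective transition maps, where each $X_i$ is a normal affinoid of pure dimension $n$ that is finite over $\B$. A point of $X$ is \emph{generic} if it lies over the Gauss point of $\B$.
\end{Def}

Finite \'etale covers of $X$ descend to some $X_i$ \cite[Proposition 11.23]{ScholzeDiamonds}. So a surjective pro-finite \'etale cover of a tower is a tower. A nonempty constructible subset of a tower contains a rank one point: it is pulled back from some $X_i$, where it contains a classical point together with a neighborhood.

\begin{Thm}[{\cite[Theorems 1.1 and 5.16]{Bhatt}}]\label{Thm:Bhatt}
Let $A$ be an excellent regular domain of characteristic zero whose Jacobson radical contains $p$, and let $\overline{A}$ be an absolute integral closure of $A$. Then $\overline{A}/p^m$ is flat over $A/p^m$ for all $m$.
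\end{Thm}

\begin{Prop}\label{Prop:Towers}
Let $X$ be a tower over $\B$.
\begin{enumerate}[(a)]
\item Let $h\in\cO^+(X)$ and $m\ge1$. Let $g$ be a section of $\cO^+$ on $\{|h|\ge|p^m|\}$ that vanishes at the generic points of $X$ in this set. Then $|gh|\le|p^m|$ at all rank one points of this set. In particular, a bounded function on $\{h\ne0\}$ that vanishes at the generic points is zero.
\item Let $L=\Qp$, let $Z\subset\A^n_{\mathbb{F}_p}$ be closed of codimension at least $2$, and let $X'\subset X$ be the set of points whose image in $\B$ specializes outside $Z$. Then $\cO^+(X)\to\cO^+(X')$ is bijective.
\end{enumerate}
\end{Prop}
\begin{proof}
Fix an algebraic closure of the fraction field of $\cO(\B)$, with Galois group $\Gamma$. Let $\overline{\B}$ be the limit of the normalizations of $\B$ in the finite subextensions. It is affinoid perfectoid, and the functions of finite level are dense in $\cO(\overline{\B})$. Let $\Sigma$ be the profinite set $\varprojlim_i\Hom_{\B}(\overline{\B},X_i)$.

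We claim that $X$ is the quotient v-sheaf $(\overline{\B}\times\underline{\Sigma})/\underline{\Gamma}$. Let $\B_1\to\B$ be a finite Galois level that dominates all components of $X_i$. By normality, $\cO(X_i)$ is the ring of $\Gamma$-invariant functions on $\B_1\times\Hom_{\B}(\B_1,X_i)$. So the geometric points of $X_i$ are the $\Gamma$-orbits of geometric points of this product. By compactness the same holds in the limit. A quasi-compact map that is surjective on geometric points is a v-cover, and the claim follows. Functions on $X$, or on $X'$, are therefore the $\Gamma$-invariant continuous maps from $\Sigma$ to the functions on $\overline{\B}$, or on $\overline{\B}'$. This reduces both parts to the case $X=\overline{\B}$.

(a) A function on a finite level of $\overline{\B}$ attains its supremum norm above the Gauss point. By density the same is true on $\overline{\B}$. Put $X_1=\{|h|\ge|p^m|\}$ and $X_2=\{|h|\le|p^m|\}$, so that $gh/p^m\in\cO^+(X_1\cap X_2)$. Let $\epsilon$ be a positive rational power of $p$. Since $H^1(X,\cO^+)$ is almost zero, we can write $\epsilon gh/p^m=u_1-u_2$ with $u_i\in\cO^+(X_i)$. The functions $\epsilon gh-p^mu_1$ and $-p^mu_2$ glue to a function on $X$. It is bounded by $|p^m|$ at the generic points, hence at all rank one points. So $|\epsilon gh|\le|p^m|$ at the rank one points of $X_1$, and we let $|\epsilon|$ tend to $1$. The last assertion follows by letting $m$ grow.

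(b) Let $A=\Z_p\langle z_1,\dots,z_n\rangle$, which is excellent and regular. For $h\in A$, the ring $\cO^+$ of the locus $|h|=1$ in $\overline{\B}$ is the $p$-adic completion of $\overline{A}[1/h]$. Covering $\overline{\B}'$ by finitely many such loci gives
\[
\cO^+(\overline{\B}')=\varprojlim_mH^0(\A^n_{\Z/p^m}\setminus Z,\ \overline{A}/p^m).
\]
We have $H^0(\A^n_{\Z/p^m}\setminus Z,\cO)=A/p^m$, since $Z$ has codimension at least $2$. By Theorem \ref{Thm:Bhatt} and flat base change, the $m$-th term of the limit is $\overline{A}/p^m$. So the limit is $\cO^+(\overline{\B})$.
\end{proof}

\section{Functions on Shimura varieties at infinite level}\label{Sec:Functions}

\subsection{Shimura varieties as towers}
Let $\hy$ be of Hodge type and of dimension $n$. The map $\cS_H^*\to\cS_V^*\to\Fl_V$ factors through the closed subspace $\Fl_H$, because $\cS_H$ is dense in $\cS_H^*$. For a diamond $T'$ over $\Fl_H$ put
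\[
\cX(T')=\cS_H^*\times_{\Fl_H}T',\qquad\cX(T')^{\inte}=\cS_H\times_{\Fl_H}T'=\Igs_H\times_{\Bun_H}T',
\]
and let $\cX(T')^{\bas}\subset\cX(T')$ be the preimage of the basic Newton stratum. Call $T\subset\Fl_{H,C}$ \emph{small} if it is a rational subdomain of $(\Fl_H\cap Q)_C$ for a standard affinoid $Q$. By Noether normalization, such a $T$ has a finite morphism $z\colon T\to\B^n_C$. The preimage of the Gauss point is the Shilov boundary of $T$.

\begin{Lem}\label{Lem:Tower}
Let $T$ be small, let $z\colon T\to\B^n_C$ be finite, and let $T'\to T$ be a surjective pro-finite \'etale cover. Then $\cX(T')$ is a tower over $\B^n_C$ whose structure map is congruent to $z$ modulo $p$. If $C=\Cp$, it is also a tower over $\B^n_{\Qp}$. Its generic points are the points above the Shilov boundary of $T$. Its boundary is cut out by finitely many elements of $\cO^+(\cX(T'))$ and contains no generic point.
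\end{Lem}
\begin{proof}
We may assume $T'=T$. At finite level, the minimal compactification for $\sH$ is normal and finite over the one for $V$. So by Theorem \ref{Thm:Siegel}(a), $\cX(T)$ is the preimage of a normal affinoid $X_K$ at some finite level $K$, and functions pulled back from $T$ are uniform limits of functions of finite level. After shrinking $K$ we can choose $z'\colon X_K\to\B^n_C$ congruent to $z$ modulo $p$ on $\cX(T)$.

We claim that $z'$ is finite. Put $R=\cO(X_K)$. By \cite[6.3.5, Theorem 1]{BGR}, it suffices to show that $R^\circ$ is integral over $\cO_C[z']+R^{\circ\circ}$. We check this on valuations. Let $R\to C'$ be a rank one geometric point, and let $C'^+\subset\cO_{C'}$ be an open valuation subring containing $\cO_C$ and the coordinates of $z'$. We must show that $R^\circ$ maps into $C'^+$.

Lift the point to $\cX(T)$. By properness, the lift extends to a $(C',C'^+)$-point $\xi$ of $\cS^*_{H,C}$. The coordinates of $z$ lie in $C'^+$, as they are congruent to those of $z'$. Since $\cO(T)^\circ$ is integral over $\cO_C\langle z\rangle$, the image of our rank one point in $T$ extends to a $(C',C'^+)$-point of $T$. By separatedness this is $\pi_{\HT}(\xi)$. Hence $\xi$ lies in $\cX(T)$, its image lies in $X_K$, and the claim follows.

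If $C=\Cp$, then $X_K$ descends to a quasi-compact open over a finite extension of $\Qp$, and we can choose $z'$ over such an extension. It is still finite there, being proper with finite fibers. Taking the limit over levels and over finite extensions gives a tower over $\B^n_{\Qp}$.

The Gauss point is the only point of $\B^n_C$ that specializes to the generic point of the reduction. So the description of the generic points follows from the congruence. Finally, the boundary of $X_K$ is Zariski closed of dimension less than $n$.
\end{proof}

\subsection{Extension from the basic locus}
\begin{Prop}\label{Prop:Hartogs}
Let $T$ be small and let $T'\to T$ be a surjective pro-finite \'etale cover.
\begin{enumerate}[(a)]
\item The Shilov boundary of $T$ lies in the basic stratum.
\item A bounded function on $\cX(T')^{\inte}$ that vanishes at the basic points is zero.
\item Suppose that $C=\Cp$, and that $d_b\ge2$ for every non-basic $b$ whose stratum meets $T$. Then $\cO^+(\cX(T'))\to\cO^+(\cX(T')^{\bas})$ is bijective.
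\end{enumerate}
\end{Prop}
\begin{proof}
Let $N\subset|T|$ be the non-basic locus, which is closed. Choose $z$ as above. Its composite with the specialization map is a closed map from $|T|$ to the affine $n$-space over the residue field of $C$. So the image $Z$ of $N$ is closed, and chains of specializations in $Z$ lift to $N$. The points of a chain in $N$ have a common rank one generization, so they lie in one Newton stratum. By Lemma \ref{Lem:Dimension},
\[
\operatorname{codim}Z\ge\min\{d_b: b\text{ is non-basic and its stratum meets }T\}\ge1 .
\]
This proves (a). Part (b) follows from (a), Lemma \ref{Lem:Tower} and Proposition \ref{Prop:Towers}(a). So does the injectivity in (c), by taking $h=1$.

For surjectivity let $g\in\cO^+(\cX(T')^{\bas})$. The image of $Z$ in $\A^n_{\mathbb{F}_p}$ is closed of codimension at least $2$, and the points of $\cX(T')$ that specialize outside it are basic. By Proposition \ref{Prop:Towers} there is a unique $g_T\in\cO^+(\cX(T'))$ that agrees with $g$ at the generic points. In the same way we get $g_{T_1}$ for every rational subdomain $T_1\subset T$, using the cover $T'\times_TT_1$.

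It remains to show that $g_T=g$ above every rational subdomain $T_0$ contained in the basic stratum. There are functions $u_0,\dots,u_r$ generating the unit ideal such that $T_0$ is the first member of the covering $T_a=\{|u_i|\le|u_a|\text{ for all }i\}$. The intersection $T_a\cap T_{a'}$ is the locus $|u_{a'}/u_a|=1$ in $T_a$, so its Shilov boundary is contained in that of $T_a$. Hence the $g_{T_a}$ glue. Every Shilov point of $T$ is a Shilov point of some $T_a$, so the glued function is $g_T$. Since $g_{T_0}=g$, we are done.
\end{proof}

We also need to know that the basic locus stays away from the boundary. See \cite{MaoWu} for the analogous statement on the special fiber.

\begin{Lem}\label{Lem:BasicGood}
The basic locus of $\cS_H^*$ is contained in $\cS_H^\circ$.
\end{Lem}
\begin{proof}
Let $b$ be the basic class. Take a nonempty small $T$ over $\Cp$ and a geometric point $t\in T(C)$ above a Shilov point. Then $t$ is basic, and $\cX(t)$ has no boundary points by Lemma \ref{Lem:Tower}. So $\Ig_H^b\times\Spd C=\cX(t)$ is quasi-compact, and the function $\delta$ pulled back along the Hodge embedding is bounded away from zero on it. By Lemma \ref{Lem:Delta}(a), its set of values is stable under $p$-th powers. Hence $\delta=1$, and all basic rank one points of $\cS_H$ are good.

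Let $O$ be a quasi-compact open subset of the basic locus of $\cS_H^*$. The constructible set $O\setminus\cS_H^\circ$ comes from finite level. If it were nonempty, it would contain there a neighborhood of a classical point, and so a classical point off the boundary. This contradicts the first paragraph.
\end{proof}

\section{Proof of Theorem \ref{Thm:Extension}}\label{Sec:Extension}

Fix $U$ and $\beta$ as in Theorem \ref{Thm:Extension}. We also write $\beta$ for the composite $U\to\Bun_W$. Any Hodge embedding $W$ of $\sG$ with $\dim W\ge4$ may be used in this section.

\subsection{Charts}
\begin{Def}
A \emph{chart} over $C$ is a pair $(\wT,\wt)$. Here $\wT$ is the universal pro-finite \'etale cover of a connected small affinoid $T\subset\Fl_{H,C}$ lying over $U$, and $\wt\in\wT(C)$. To \emph{shrink} the chart is to replace $T$ by a connected rational neighborhood of the image of $\wt$. The new chart has a unique pointed map to the old one over $T$.
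\end{Def}

The space $\wT$ is affinoid perfectoid \cite[Lemma 15.3]{ScholzeDiamonds}. Every pro-finite \'etale cover of it has a section through any given point above $\wt$. Since $C$ is algebraically closed, an \'etale neighborhood of $\wt$ has a section over an open neighborhood. Every open neighborhood of $\wt$ contains the image of a shrinking, because the finite levels of $\wT\to T$ are local isomorphisms at $C$-points.

\begin{Lem}\label{Lem:Cover}
For each $b\in|U|$ choose a chart $\wT_b$ over $\Cp$ whose base point lies in the stratum of $b$. Then $\coprod_b\wT_b\to U$ is a v-cover.
\end{Lem}
\begin{proof}
By (I1), such charts exist and $\coprod_bT_b\to U$ is universally open. It is surjective on points and representable in locally spatial diamonds, so it is a v-cover. The maps $\wT_b\to T_b$ are v-covers too.
\end{proof}

\begin{Lem}\label{Lem:Lifting}
Let $(\wT,\wt)$ be a chart over $C$ and let $\mathcal{P}\colon\wT\to\Bun_G$ be a morphism. Let $t'\colon\Spd C\to\Fl_G$ be a lift of $\mathcal{P}|_{\wt}$, not necessarily over $\Spd\Cp$. After shrinking, $t'$ extends to a lift $s\colon\wT\to\Fl_G$ of $\mathcal{P}$. If $t'$ is a morphism over $\Spd\Cp$, then so is $s$.
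\end{Lem}
\begin{proof}
Give $\wT$ the untilt defined by $\wT\to\Spd C\xrightarrow{t'}\Fl_G\to\Spd\Cp$. The modifications of $\mathcal{P}$ of type $\mu$ at this untilt form a space over $\wT$ that is, \'etale locally, a constant family of flag varieties. After shrinking it is constant, and we take the constant section through the modification given by $t'$.

The modified bundle is trivial at $\wt$. By \cite[Theorem III.2.4]{FS}, after shrinking it comes from a $\underline{G(\Qp)}$-torsor. The quotient of this torsor by a compact open subgroup is \'etale over $\wT$, so after shrinking it has a section through the point given by $t'$. The remaining torsor is pro-finite \'etale, and so it too has a section through that point. A modification together with a trivialization is a lift to $\Fl_G$.
\end{proof}

Call a chart \emph{adapted} if it is given a lift $s\colon\wT\to\Fl_G\cap Q$ of $\beta$ over $\Spd\Cp$, for a standard affinoid $Q\subset\Fl_W$. By (I1) and Lemma \ref{Lem:Lifting}, every chart has an adapted shrinking. On an adapted chart, $\Igs_W^*\times_{\Bun_W}\wT=\cV_Q\times_Q\wT$. So for a diamond $Y$ over $\wT$ we have
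\begin{equation}\label{Eq:Affine}
\Hom_\beta(Y,\Igs_W^*)=\Hom_Q(Y,\cV_Q)=\Hom_{\cO^+(Q)\text{-alg}}\bigl(\cO^+(\cV_Q),\cO^+(Y)\bigr).
\end{equation}
From now on the charts $\wT_b$ of Lemma \ref{Lem:Cover} are taken to be adapted.

\subsection{Uniqueness and good reduction}
\begin{Lem}\label{Lem:Unique}
\begin{enumerate}[(a)]
\item On an adapted chart, two morphisms $\cX(\wT)^{\inte}\to\Igs_W^*$ over $\beta$ that agree on the basic locus are equal.
\item A morphism $\Igs_H|_U\to\Igs_W$ over $\beta$ factors through the closed immersion $j$ if its restriction to $\Igs_H^{\bas}$ does.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (a) follows from \eqref{Eq:Affine} and Proposition \ref{Prop:Hartogs}(b). For (b) we may pull back to the charts $\wT_b$. We must then show that the resulting map $\cX(\wT_b)^{\inte}\to\cV_Q\cap\cS_W$ lands in $\cS_G$. Inside $\cV_Q\cap\cS_W$, the subspace $\cS_G$ is cut out by the ideals of the Zariski closures of its images in the affinoids $\cV_{Q,M}$. Elements of these ideals pull back to bounded functions that vanish on the basic locus. They are zero by Proposition \ref{Prop:Hartogs}(b).
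\end{proof}

\begin{Lem}\label{Lem:Dichotomy}
Let $\Psi\colon\Igs_H|_U\to\Igs_W^*$ be a morphism over $\beta$. Then $\Psi$ maps every good rank one point to a good point or to a boundary point. If $\Psi$ lands in $\Igs_W$, then it maps $\Igs_H^\circ|_U$ into $\Igs_W^\circ$.
\end{Lem}
\begin{proof}
By (I3), a good rank one geometric point factors through some $\Spd\kappa\to\Igs_H^\circ|_U$. Its isocrystal over $\kappa$ descends to $k$. So the composite with $\Psi$ lifts to a fiber of $\Igs_W^*$ over $\Spd k$, and Lemma \ref{Lem:Delta}(b) gives the first assertion. For the second, the good points of the tower $\cX(\wT_b)$ whose image is not good form a constructible set. It has no rank one points, so it is empty.
\end{proof}

With Lemma \ref{Lem:Cover} and (I2), these lemmas give the injectivity in Theorem \ref{Thm:Extension} and its last assertion.

\subsection{Extension to the minimal compactification}
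Assume now that $d_b\ge2$ for all non-basic $b\in|U|$. Let $\Psi_0\colon\Igs_H^{\bas}\to\Igs_W$ be a morphism over $\beta$. By Lemma \ref{Lem:BasicGood} it induces morphisms on the spaces $\cX(\wT_b)^{\bas}$. By \eqref{Eq:Affine} and Proposition \ref{Prop:Hartogs}(c), these extend to morphisms
\[
\psi_b\colon\cX(\wT_b)\to\Igs_W^*
\]
over $\beta$, which we may also view as morphisms to the relevant $\cV_Q$.

\begin{Prop}\label{Prop:Glue}
The restrictions of the $\psi_b$ to $\cX(\wT_b)^{\inte}$ descend to a morphism $\Psi\colon\Igs_H|_U\to\Igs_W^*$ over $\beta$ that extends $\Psi_0$.
\end{Prop}
\begin{proof}
Let $Y=\wT_b\times_U\wT_{b'}$. By Lemma \ref{Lem:Cover}, we must show that the pullbacks of $\psi_b$ and $\psi_{b'}$ to $\Igs_H\times_{\Bun_H}Y$ agree. Their equalizer is closed, since $\Igs_W^*\to\Bun_W$ is separated. So it suffices to compare them above each rank one geometric point of $Y$.

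Write such a point as $\Spd C\to Y$, where $C$ is the untilt given by the first projection. Choose a chart $(\wT,\wt)$ over $C$ with $T\subset T_{b,C}$, and a map $\wT\to\wT_b$ over $T_b$ that takes $\wt$ to the first component of our point. Apply Lemma \ref{Lem:Lifting} to the datum $\hy$ and the second component. After shrinking, we get a second lift $\wT\to\Fl_H$ of $\wT\to U$. After shrinking again it lands in $T_{b'}$, and then it lifts to $\wT_{b'}$ through the given point.

Thus our point extends to a map $\wT\to Y$, and $\wT$ is adapted through $\wT_b$. The pullbacks of $\psi_b$ and $\psi_{b'}$ to $\cX(\wT)^{\inte}$ both agree with $\Psi_0$ on the basic locus. They are equal by Lemma \ref{Lem:Unique}(a).
\end{proof}

\subsection{Avoiding the boundary}
\begin{Prop}\label{Prop:Boundary}
The morphism $\Psi$ lands in $\Igs_W$.
\end{Prop}
\begin{proof}
Fix $b\in|U|$, and write $(\wT,\wt)$ for the chart $\wT_b$ and $\psi$ for $\psi_b$. Let $\cF$ be the Berkovich space of $\cX(\wt)$, which is compact. Its interior part $\cF^{\inte}$ is the set of rank one points of $\Ig_H^b\times\Spd\Cp$. It suffices to show that the set $P\subset\cF^{\inte}$ of points that $\psi$ maps to the boundary is empty.

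\emph{Step 1: $P$ is open and closed in $\cF^{\inte}$.} Let $\delta$ and $\delta'$ be the distances to the boundary, pulled back to $\cF$ along the Hodge embedding of $\sH$ and along $\psi$ respectively. Thus $\cF^{\inte}=\{\delta>0\}$ and $P=\{\delta>0,\ \delta'=0\}$. By Lemma \ref{Lem:Dichotomy}, $\delta=1$ implies $\delta'\in\{0,1\}$. By compactness, there is an $r<1$ such that $\delta\le r$ whenever $2^{-p}\le\delta'\le2^{-1}$. Choose $N$ with $r^N\le2^{-p}$.

By Proposition \ref{Prop:Glue}, both functions on $\cF^{\inte}$ come from morphisms defined on $\Ig_H^b$. So by Lemma \ref{Lem:Delta}(a), the set of values of $(\delta,\delta')$ on $\cF^{\inte}$ is stable under $p$-th powers and $p$-th roots. At a point of $\cF^{\inte}$ with $0<\delta'<1$, choose $i\in\Z$ with $2^{-p}\le(\delta')^{p^i}\le2^{-1}$. Then $\delta^{Np^i}\le r^N\le(\delta')^{p^i}$. Hence at every point of $\cF^{\inte}$ either $\delta'=0$ or $\delta'\ge\delta^N$. This proves the claim.

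\emph{Step 2: $P$ is empty.} Suppose that $w\in P$. Choose $h\in\cO^+(\cX(\wT))$ vanishing on the boundary with $h(w)\ne0$, and choose $m$ with $|p^m|<|h(w)|$. Choose finitely many $u_i\in\cO^+(\cV_Q)$ that cut out the boundary of $\cV_Q$, and put $\gamma=\max_i|u_i\circ\psi|$.

The good locus of $\cV_Q$ is quasi-compact. By Lemmas \ref{Lem:BasicGood} and \ref{Lem:Dichotomy}, it contains the images of the basic rank one points. So $\gamma$ is bounded away from zero on these points. By Step 1, the zero set of $\gamma$ is open and closed in the compact set $\cF\cap\{|h|\ge|p^m|\}$. We can therefore choose an integer $a$ such that $\gamma>|p^a|$ at all basic rank one points, and such that the quasi-compact open set
\[
\{|h|\ge|p^m|,\ \gamma=|p^a|\}\subset\cX(\wT)
\]
does not meet $\cX(\wt)$. Now $\cX(\wt)$ is the intersection of the preimages of the quasi-compact open neighborhoods of $\wt$. By compactness of the constructible topology, the displayed set becomes empty after shrinking the chart.

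The locus $\gamma\le|p^a|$ is then open and closed in $\{|h|\ge|p^m|\}$. Its indicator function $g$ vanishes at the generic points, since these are basic. Proposition \ref{Prop:Towers}(a) gives $|gh|\le|p^m|$ at rank one points. This fails at $w$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Thm:Extension}]
Let $\Igs_H^{\bas}\to\Igs_G$ be a morphism over $\beta$, and let $\Psi_0$ be its composite with $\Igs_G\to\Igs_W$. By Propositions \ref{Prop:Glue} and \ref{Prop:Boundary}, $\Psi_0$ extends to $\Igs_H|_U\to\Igs_W$. The extension factors through $\Igs_G$ by Lemma \ref{Lem:Unique}(b).
\end{proof}

\section{Functoriality}\label{Sec:Functoriality}

\subsection{The basic group}
The next lemma is known, see \cite{KMS}. We include the short proof, which follows Kisin's version of Tate's argument \cite[Section 2.1]{Kisin}.

\begin{Lem}\label{Lem:BasicGroup}
\begin{enumerate}[(a)]
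\item If $x$ is a basic point, then $I_x$ is connected reductive and the maps \eqref{Eq:Realizations} are isomorphisms. The v-sheaf $\Ig_x$ is a profinite set, and the orbits of $I_x(\A_f)$ on it are open and closed.
\item There are a basic point $x$ and a maximal torus $\mathsf{T}\subset\sH$ with an embedding $\mathsf{T}\subset I_x$ that is compatible with $I_{x,\A_f^p}\simeq\sH_{\A_f^p}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) By Lemma \ref{Lem:BasicGood} and (I4), $\Ig_x$ is profinite and the orbits of $\sH(\A_f^p)\times J_x(\Qp)$ are open and closed. The stabilizer $I_x(\Q)$ of the base point is therefore cocompact. Hence $I_x(\Q_\ell)$ is cocompact in $\sH(\Q_\ell)$ for all $\ell\ne p$. Choose $\ell$ such that $\sH_{\Q_\ell}$ is split. Then $I_{x,\Q_\ell}$ contains a Borel subgroup \cite[Proposition 9.3]{BorelTits}. As its identity component is reductive, it equals $\sH_{\Q_\ell}$. So at each place, \eqref{Eq:Realizations} is a closed immersion into a connected group of the same dimension, hence an isomorphism. The statement over $\A_f^p$ follows because $\End(A_x)\otimes\Z_\ell$ is saturated in the endomorphisms of the Tate module.

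(b) By weak approximation there is a maximal torus $\mathsf{T}$ that is elliptic at $p$ and through which a point of $\mathsf{Y}$ factors. A corresponding special point has good reduction, and gives a point $x$ by (I3). Its isocrystal has a reduction to $\mathsf{T}$ by (I2), so it is basic. The torus acts on $A_x$ by complex multiplication, which gives the embedding.
\end{proof}

\subsection{Extension of scalars}
Let $F$ be a totally real field, let $x$ be basic, and let $M$ be $\sH$ or $I_x$. Let $M^1$ be the identity component of the kernel of the similitude character, so that $M=\Gm\cdot M^1$. Put
\[
M'=\Gm\cdot\Res_{F/\Q}M^1_F\subset\Res_{F/\Q}M_F .
\]
The conjugacy class $\mathsf{Y}'$ containing $\mathsf{Y}$ makes $(\sH',\mathsf{Y}')$ a Shimura datum. It has the Hodge embedding given by $V\otimes F$ with the trace of the symplectic form. Let $x'$ be the image of $x$ under the map $\Igs_H\to\Igs_{H'}$ of (I2). Then $A_{x'}=A_x\otimes F$.

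\begin{Lem}\label{Lem:BaseChange}
The point $x'$ is basic and $I_{x'}=(I_x)'$. For a suitable $F$, the group $J_{x'}$ is quasi-split.
\end{Lem}
\begin{proof}
The center of $\sH$ is central in $\sH'$, so $x'$ is basic. The action of $(I_x)'$ on $A_x\otimes F$ embeds it in $I_{x'}$. By Lemma \ref{Lem:BasicGroup}, both groups are connected of dimension $\dim\sH'$. For the last assertion, choose $F$ so that $F\otimes\Qp$ is a field over which $J_x$ splits. This is possible by weak approximation and Krasner's lemma.
\end{proof}

\subsection{The basic locus}
We need to know that the basic locus is a single isogeny class. Shen and Wu \cite{ShenWu} prove basic uniformization by constructing CM lifts. We give a different argument for the statement we use, valid for every $p$.

\begin{Prop}\label{Prop:Transitive}
If $x$ is basic, then $\Ig_x=I_x(\Q)\backslash I_x(\A_f)$.
\end{Prop}
\begin{proof}
We must show that $I_x(\A_f)$ acts transitively.

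\emph{Step 1: $J_x$ is quasi-split.} An orbit defines a nonempty open and closed subset of the basic locus of $\cS_H^*$, stable under $\sH(\A_f)$. By Lemma \ref{Lem:QuasiSplit} and Proposition \ref{Prop:Hartogs}(c), its indicator function extends uniquely above every small affinoid. We obtain an $\sH(\A_f)$-invariant idempotent on $\cS_H^*$. Since $\sH(\A_f)$ acts transitively on the connected components \cite[Proposition 2.2]{DeligneTravaux}, this idempotent is $1$. So there is only one orbit.

\emph{Step 2: two sets of the same size.} In general, transitivity does not depend on the choice of $x$. Take $x$ as in Lemma \ref{Lem:BasicGroup}(b), put $I=I_x$, and choose $F$ such that $J_{x'}$ is quasi-split. For $M\in\{\sH,I\}$, let $\mathfrak{K}(M)$ be the set of classes in $H^1(\Q,M)$ that are trivial at every place and have trivial image in $H^1(\Q,M')$. This set is finite, and by \cite[Theorem 5.13]{Borovoi} it depends only on the map of Galois modules $\pi_1(M)\to\pi_1(M')$. The groups $\sH$ and $I$ share the maximal torus $\mathsf{T}$, and they have the same coroots, as one sees over $\Q_\ell$. The same holds for $\sH'$ and $I'$, with the torus obtained from $\mathsf{T}$ by the same construction. Hence $|\mathfrak{K}(\sH)|=|\mathfrak{K}(I)|$.

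\emph{Step 3: an upper bound.} The algebra $R=\End_{\Q}(F)$ acts on $V\otimes F$ and on $A_{x'}=A_x\otimes F$, and its centralizer in $M'$ is $M$. A point $z\in\Ig_{x'}$ identifies the Tate modules and the isocrystal of $A_z$ with those of $A_{x'}$. Let $\Ig^R\subset\Ig_{x'}$ be the set of $z$ for which the resulting action of $R$ comes from a map $R\to\End^0(A_z)$.

By Step 1 we can write $z=x'g$ with $g\in I'(\A_f)$. Then $z\in\Ig^R$ if and only if $gRg^{-1}\subset\End^0(A_{x'})$. This says that the image of $g$ in $(I'/I)(\A_f)$ is a rational point. We get an injection
\[
\Ig^R/I(\A_f)\to I'(\Q)\backslash(I'/I)(\Q)=\ker\bigl(H^1(\Q,I)\to H^1(\Q,I')\bigr).
\]
The classes in its image are trivial at all finite places. They are also trivial at infinity, because a real place of $F$ gives a retraction $I'_{\mathbb{R}}\to I_{\mathbb{R}}$. So $I(\A_f)$ has at most $|\mathfrak{K}(I)|$ orbits on $\Ig^R$.

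\emph{Step 4: a lower bound.} Choose $t\in\Fl_H(\Cp)$ and an isomorphism $\BL(t)\simeq\cE_x$. This identifies $\Ig_{x'}$ with the fiber of $\cS_{H'}$ over $t$. Represent each class in $\mathfrak{K}(\sH)$ by a point $q\in(\sH'/\sH)(\Q)$, and lift $q$ to $g=(g_\infty,g_f)\in\sH'(\A)$. For the trivial class take $g=1$. The stabilizer $\sH_q$ of $q$, with the domain $g_\infty\mathsf{Y}$, is a Shimura subdatum of $(\sH',\mathsf{Y}')$. Let $Z_q\subset\Ig_{x'}$ be the fiber over $t$ of the translate $\cS_{H_q}\cdot g_f$.

Over $\mathbb{C}\simeq\Cp$, the elements $g_p$ and $g_\infty$ differ by an element of $\sH$. So conjugation by $g_p$ identifies $H$ with $H_q$ and matches the Hodge cocharacters. Hence $Z_q$ is the translate of the fiber of $\cS_{H_q}$ over a basic point. It is nonempty by Lemma \ref{Lem:BasicGroup}(b), and it is stable under $I(\A_f)$ by (I1) and (I2).

For $r\in R$, the element $grg^{-1}$ is a rational endomorphism of $V\otimes F$ that commutes with $\sH_q$. It therefore acts on the universal abelian variety over $\cS_{H_q}$, and this shows that $Z_q\subset\Ig^R$. If $Z_{q_1}$ meets $Z_{q_2}$, then the equality $\cS_{H'}(\Cp)=\sH'(\Q)\backslash\mathsf{Y}'\times\sH'(\A_f)$ shows that $q_2\in\sH'(\Q)q_1$.

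Thus $\Ig^R$ contains $|\mathfrak{K}(\sH)|$ disjoint nonempty $I(\A_f)$-stable subsets. By Steps 2 and 3, each is a single orbit. The subset attached to the trivial class is $\Ig_x$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Functoriality}}
The basic stratum of $\Bun_{H,\mu^{-1}}$ is $[\Spd k/\underline{J_x(\Qp)}]$. So a morphism $\Igs_H^{\bas}\to\Igs_G$ over $\beta_f$ is the same as an $f_p$-equivariant map $\Ig_x\to\Ig_y$. The group $\underline{I_x(\A_f)}$ acts on $\Ig_y$ through $f$, and $I_x(\Q)$ fixes the base point by Section \ref{Sub:Iy}. By Proposition \ref{Prop:Transitive}, there is a unique equivariant pointed map $\Ig_x\to\Ig_y$, namely $xg\mapsto yf(g)$. Let $\Phi_f^{\bas}\colon\Igs_H^{\bas}\to\Igs_G$ be the corresponding morphism. The injectivity in Theorem \ref{Thm:Extension} now gives the uniqueness in (a), and it will give (b) once existence is known.

For existence, choose $F$ such that $J_{x'}$ is quasi-split. Let $y'$ be the image of $y$ under the Hodge embedding $W\otimes F$ of $\sG$, so that $A_{y'}=A_y\otimes F$. The group $I_x^1$ is connected with compact real points, so the character $c\circ f$ is trivial on it. Hence $\Res_{F/\Q}f$ makes $I_{x'}=(I_x)'$ act on $A_y\otimes F$, preserving the polarization up to $\Gm$. This is a homomorphism $f'\colon I_{x'}\to I_{y'}$ that extends $f$.

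By Lemma \ref{Lem:QuasiSplit} and Theorem \ref{Thm:Extension}, $\Phi_{f'}^{\bas}$ extends to a morphism $\Igs_{H'}|_{U_{f'}}\to\Igs_{W\otimes F}$ over $\beta_{f'}$. The two composites
\[
\Bun_H\to\Bun_{H'}\xrightarrow{\beta_{f'}}\Bun_{W\otimes F},\qquad\Bun_H\xrightarrow{\beta_f}\Bun_G\to\Bun_{W\otimes F}
\]
agree, since both twist $\cE_{y'}$ along the same map $J_x\to J_{y'}$. In particular $U_f$ maps into $U_{f'}$, and we obtain a morphism
\[
\Igs_H|_{U_f}\to\Igs_{H'}|_{U_{f'}}\to\Igs_{W\otimes F}
\]
over $\beta_f$. On $\Ig_x$ it is $xg\mapsto y'f(g)$, so on the basic locus it factors through $\Phi_f^{\bas}$. By Lemma \ref{Lem:Unique}(b), it factors through a morphism $\Phi_f\colon\Igs_H|_{U_f}\to\Igs_G$ over $\beta_f$ that extends $\Phi_f^{\bas}$.

For $g\in\sH(\A_f^p)$, the morphisms $z\mapsto\Phi_f(zg)$ and $z\mapsto\Phi_f(z)f^p(g)$ agree on the basic locus, hence everywhere. The equalizer of the corresponding two morphisms on $\Igs_H|_{U_f}\times\underline{\sH(\A_f^p)}$ is closed and contains all points. So $\Phi_f$ is equivariant. It preserves the good loci by Theorem \ref{Thm:Extension}. This proves (a) and (b).

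In the situation of (c), we have a pointed map $\Ig_x\to\Ig_y$ that is equivariant for $(f^p,f_p)$. Comparing stabilizers shows that $(f^p,f_p)$ maps $I_x(\Q)$ into $I_y(\Q)$. Now $I_x(\Q)$ is Zariski dense in $I_x$. So every local component of $(f^p,f_p)$ maps $I_x$ into $I_y$ and is defined over $\Q$. These components agree on $I_x(\Q)$, so they define a single homomorphism $f$. \qed

\subsection{Consequences}
\begin{Cor}\label{Cor:Big}
For every connected reductive group $I$ over $\Q$ there is a v-stack $\mathbf{Igs}_I$ over $\Bun_I$ with an action of $\underline{I(\A_f^p)}$, functorial for all homomorphisms, with the following property. If $y$ is a basic point for a datum $\gx$ of Hodge type, then the restriction of $\mathbf{Igs}_{I_y}$ to $\Bun_{G,\mu^{-1}}\subset\Bun_G\simeq\Bun_{I_y}$ is equivariantly isomorphic to $\Igs_G$.
\end{Cor}
\begin{proof}
Put $\mathcal{B}_I=\Bun_I\times[\Spd k/\underline{I(\A_f^p)}]$. Consider the essentially small category of tuples $D=(\sH,\mathsf{Y},x,U)$, where $\hy$ is of Hodge type, $x$ is basic, and $U$ is a nonempty open substack of $\Bun_{H,\mu^{-1}}$. A morphism $D_1\to D_2$ is a homomorphism $f\colon I_{x_1}\to I_{x_2}$ with $\beta_f(U_1)\subset U_2$. By Theorem \ref{Thm:Functoriality}, the stacks $\mathcal{I}_D=[\Igs_H|_U/\underline{\sH(\A_f^p)}]$ over $\mathcal{B}_{I_x}$ are functorial in $D$.

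Let $\mathcal{I}_I$ be the colimit of the $\mathcal{I}_D$ over all pairs $(D,f\colon I_x\to I)$, and put $\mathbf{Igs}_I=\mathcal{I}_I\times_{\mathcal{B}_I}\Bun_I$. This is functorial in $I$.

Let $I=I_y$ and $U_0=\Bun_{G,\mu^{-1}}$. Colimits commute with base change, so restricting $\mathcal{I}_I$ to $U_0$ replaces each $U$ by $U\cap\beta_f^{-1}(U_0)$. This operation is right adjoint to the inclusion of the full subcategory of pairs with $\beta_f(U)\subset U_0$, so it is a cofinal functor. That subcategory has the final object $((\sG,\mathsf{X},y,U_0),\mathrm{id})$. Hence the restriction is $[\Igs_G/\underline{\sG(\A_f^p)}]$.
\end{proof}

\begin{Cor}\label{Cor:Integral}
In the situation of Theorem \ref{Thm:Functoriality}(a), let $\mathcal{H}$ and $\mathcal{G}$ be any parahoric models of $H$ and $G$. Let $\mathscr{S}_{\mathcal{H}}$ and $\mathscr{S}_{\mathcal{G}}$ be the canonical integral models, and let $\mathrm{Sht}_{\mathcal{G},\mu}$ be the stack of $\mathcal{G}$-shtukas bounded by $\mu$. After base change to $\Spd k$, there is an $f^p$-equivariant morphism
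\[
\mathscr{S}_{\mathcal{H}}^\diamond\times_{\beta_f,\Bun_G}\mathrm{Sht}_{\mathcal{G},\mu}\to\mathscr{S}_{\mathcal{G}}^\diamond
\]
over $\mathrm{Sht}_{\mathcal{G},\mu}$ that lifts $\Phi_f$.
\end{Cor}
\begin{proof}
The source maps to $\Igs_H^\circ|_{U_f}$, and $\mathscr{S}_{\mathcal{G}}^\diamond=\Igs_G^\circ\times_{\Bun_G}\mathrm{Sht}_{\mathcal{G},\mu}$ by \cite[Theorem VII]{DvHKZ}.
\end{proof}

\section{An example}\label{Sec:Example}

We prove Theorem \ref{Thm:Example}. Let $\sG$ be the group of $F$-linear symplectic similitudes of $F^{2e}$ with multiplier in $\Gm$, and let $\sH$ be the same group for $F^2$. With their usual Shimura data, these are of PEL type and unramified at $p$. Let $E$ be a supersingular elliptic curve over $k$ and put $D=\End^0(E)$. The abelian varieties $E\otimes\cO_F$ and $E^e\otimes\cO_F$, with level structures, give basic points $x$ and $y$. The groups $I_x$ and $I_y$ consist of the elements with multiplier in $\Gm$ in $(D\otimes F)^\times$ and in $\mathrm{GU}_e(D\otimes F)$.

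\subsection{The homomorphism}
The representation $\Sym^{2e-1}\otimes\det^{1-e}$ of $\mathrm{GL}_2$ has the same central character as the standard one. So it has a form $D^\times\to\mathrm{GL}_e(D)$ over $\Q$. This preserves a positive definite hermitian form up to the reduced norm. Every positive rational number is a reduced norm, so the hermitian form is isometric to the standard one. Extending scalars to $F$ gives $f\colon I_x\to I_y$.

Consider an $H$-bundle coming from an abelian variety with slopes $s\le1-s$. In the same normalization, its image under $\beta_f$ has slopes $\frac12+i(\frac12-s)$, where $i$ runs over the odd integers with $|i|\le2e-1$. So $U_f$ is defined by the condition
\[
(2e-1)(1-2s)\le1 .
\]
Choose $s\in\frac1d\Z$ with $d(1-2s)\in\{1,2\}$. This class is non-basic, and it lies in $U_f$ because $d\ge4e-2$. Its Newton stratum in the Hilbert modular variety is nonempty \cite{GorenOort}.

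\subsection{The monodromy}
Let $K$ be the function field of a component of a central leaf in this stratum, at some finite level. Let $A$ be the universal abelian variety over $K$, and let $r$ be the Galois representation on its prime-to-$p$ Tate module.

We first check that the $\lambda$-adic monodromy group of $A$ is $\mathrm{SL}_2$. Its identity component is semisimple \cite[Corollaire 3.4.13]{DeligneWeil}, so otherwise it would be finite. In that case $A$ has a model over a finitely generated field whose Galois group acts on $V_\lambda A$ through a procyclic quotient. By the theorem of Zarhin and Mori \cite[Chapitre XII]{MoretBailly}, $A$ then has $F$-linear endomorphisms outside $F$, so it is of CM type. By Grothendieck's theorem \cite{Oort}, it is isogenous over $\overline{K}$ to an abelian variety over $k$. A generic point of the Igusa variety would then be defined over $k$. This is impossible, since the leaf has positive dimension.

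Let $z\in\Igs_H^\circ(\Spd\overline{K})$ be given by $A$ and a level structure. Then $\tau z=z\cdot r(\tau)$ for $\tau\in\Aut(\overline{K}/K)$. By Theorem \ref{Thm:Functoriality} and (I3), the point $\Phi_f(z)$ is given by an abelian variety $B$ of dimension $de$ over $\overline{K}$, with an action of $F$ and a level structure. After a finite extension of $K$, we may assume that $B$, its polarization and its endomorphisms are defined over $K$. Let $r'$ be its Galois representation. Then
\[
\Phi_f(z)\cdot r'(\tau)=\tau\Phi_f(z)=\Phi_f(z)\cdot f^p(r(\tau)).
\]
So $u(\tau)=f^p(r(\tau))r'(\tau)^{-1}$ is a self-quasi-isogeny of $B$. Such elements commute with $r'$, so $u$ is a continuous homomorphism. Its image is compact and countable, hence finite. After a further finite extension of $K$ we have $r'=f^p\circ r$. Therefore $V_\lambda B\simeq\Sym^{2e-1}V_\lambda A$ for all $\lambda\nmid p$, which proves Theorem \ref{Thm:Example}. \qed

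\end{document}
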